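# The Exceptions to Nagata's Inequality for Fat Points on $\mathbf P^2$

Claude

*Autonomous unpublished manuscript*

*For $r\ge 9$, the $r$-tuples of points of $\mathbf P^2$ which violate Nagata's inequality are shown to form a set whose codimension is either $\lfloor\sqrt r\rfloor-2$ or $\lfloor\sqrt r\rfloor-1$. Both values occur. Thus the inequality, and the bounds it imposes on resolutions of fat point ideals, survive any $\lfloor\sqrt r\rfloor-3$ algebraic conditions on the points. The ground field is $\mathbf C$.*

## I. Introduction

Let $p_1,\dots,p_r$ be distinct points of $\mathbf P^2$, let $Z=p_1+\cdots+p_r$, and let $I_{mZ}$ be the ideal generated by the forms which vanish to order at least $m$ at each point. The first thing to ask about the Hilbert function or minimal free resolution of $I_{mZ}$ is the degree in which the ideal begins. Counting conditions shows that this degree is at most about $m\sqrt r$. We say that the points *satisfy Nagata's inequality* if
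$$\sum_i \operatorname{mult}_{p_i}C\le \sqrt r\,\deg C$$
for every plane curve $C$. This says that the count is asymptotically correct, or equivalently that the multipoint Seshadri constant of the points has its largest possible value, $1/\sqrt r$.

Much is known at two extremes. For points of a plane cubic, Harbourne determined the Hilbert functions of all fat point ideals [4]. He also found their resolutions for points of a conic, and in some cases for points of a cubic [5]. For $r\ge 9$ very general points, Nagata proved the inequality when $r$ is a square and conjectured it in general [9]. His conjecture was recently proved in [10]; see [11], [6] and [1] for accounts and extensions.

These proofs show that the exceptions lie in a countable union of proper closed subsets. They do not say how large the subsets are, so they do not apply once the points are required to satisfy even a single equation. This is a real concern when $\sqrt r$ is irrational: Lesieutre [8] found an irrational class which is numerically effective for ten very general points, but fails to be so along infinitely many hypersurfaces of configurations.

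Here we determine the codimension of the exceptions, to within one. Let $U_r\subset(\mathbf P^2)^r$ be the variety of $r$-tuples of distinct points, and let $B_{d,m}\subset U_r$ be the closed subset where $(I_{mZ})_d\neq0$. By Lemma II.1, the tuples violating Nagata's inequality form the union of the sets $B_{d,m}$ with $d<m\sqrt r$. Let $c(r)$ be the least codimension in $U_r$ of a component of one of these sets.

**Theorem I.1:** *Let $r\ge 9$ and $n=\lfloor\sqrt r\rfloor$. Then*
$$n-2\le c(r)\le n-1.$$
*The lower bound is attained for $r=10$ and $r=11$, and the upper bound is attained whenever $r$ is a square.*

For $r$ not a square, Nagata's conjecture is the statement $c(r)\ge1$, and we know of no earlier bound beyond it. We do not assume this statement, so we obtain a new proof of it as well.

**Corollary I.2:** *Let $r\ge9$ and $n=\lfloor\sqrt r\rfloor$. Distinct points $p_1,\dots,p_r$ satisfy Nagata's inequality in each of the following cases:*

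*(a) they form a very general point of any irreducible subvariety of $U_r$ of codimension at most $n-3$;*

*(b) their affine coordinates generate a field of transcendence degree at least $2r-n+3$ over $\mathbf Q$;*

*(c) $p_1,\dots,p_{r-k}$ are very general and the remaining $k$ points are arbitrary, where $2k\le n-3$.*

*In each case, for every $m\ge1$, the scheme $mZ$ imposes independent conditions in all degrees $d>(m+1)\sqrt r-3$, and all minimal generators of $I_{mZ}$ lie in degrees $d$ with $m\sqrt r\le d\le (m+1)\sqrt r-1$.*

For nonsquares $r\ge12$ we do not know which of the two values $c(r)$ takes. Nor do we determine the Betti numbers within the range of degrees just given.

We now describe our approach. For very general points one may choose a convenient degeneration. Here the degeneration must take place inside an unknown subvariety, say of codimension $c$. Two facts make this possible. First, every component of $B_{d,m}$ specializes to the same scheme, namely $r$ points infinitely near along a line $L$. Second, this scheme is a smooth point of the parameter space, so dimensions can be counted near it.

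We regard $L$ as a component of a curve of degree $n$ with $n-1$ nodes. If $c\le n-3$, the dimension count yields a surface of smoothings of this curve which are compatible with the unknown subvariety. Each arc in this surface produces a negative curve on a model of $L\times\mathbf P^1$. The model depends on a vector $w$ which records how fast the nodes are smoothed, and $w$ moves a definite distance as the arc varies. For each $w$ the negative curve is unique, so by connectedness it does not change. A differentiation argument shows that no one curve stays negative over such a distance.

Several ingredients come from earlier work. Colliding the points along a curve and passing to a normal cone are steps of the proof in [10], [11], where the curve is a cubic. Lemma II.2 is a standard slope estimate, and Bruce [1] uses such estimates for cycles of curves. Uniqueness of the negative curve in Picard rank two is familiar from the study of weighted projective planes (see [2]). The differentiation argument adapts those of Ein–Lazarsfeld [3] and Xu [12].

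## II. Background on Surfaces, Curves and Resultants

This section collects four lemmas. Throughout the paper, $r\ge9$ and $n=\lfloor\sqrt r\rfloor$.

Given distinct points $p_1,\dots,p_r$, let $X$ be their blowing up. Let $e_0$ be the pullback of the class of a line, and let $e_1,\dots,e_r$ be the exceptional classes.

**Lemma II.1:** *The following are equivalent:*

*(a) the points satisfy Nagata's inequality;*

*(b) the class $D=\sqrt r\,e_0-e_1-\cdots-e_r$ is numerically effective;*

*(c) $(I_{mZ})_d=0$ whenever $d<m\sqrt r$.*

**Proof:** Clearly (a) and (b) are equivalent and imply (c). Suppose $D\cdot C<0$ for some curve $C$. Since $D^2=0$, the class $D-\varepsilon C$ has positive square and meets $e_0$ positively for small $\varepsilon>0$. It is therefore big, and hence so is $D$. Bigness is an open condition, so $\lambda e_0-e_1-\cdots-e_r$ is big for some rational $\lambda<\sqrt r$. A multiple of this class is effective, so (c) fails. $\diamondsuit$

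We next fix a family of curves. Let $q(x)=x^{n-1}-1$, with roots $a_1,\dots,a_{n-1}$. For $t\in\mathbf C^{n-1}$, let $T_t(x)$ be the polynomial of degree at most $n-2$ with $T_t(a_i)=t_i$ for all $i$, and put
$$F_t(x,y)=y\,\bigl(q(x)-y^{n-1}\bigr)-T_t(x).$$
This defines a curve $\Sigma_t\subset\mathbf P^2$ of degree $n$. The curve $\Sigma_0$ is the union of the line $L$ given by $y=0$ and a smooth curve $Q$ of degree $n-1$. These meet transversally at the points $(a_i,0)$.

By the Morse lemma with parameters, near $(a_i,0)$ there are analytic coordinates $X_1,X_2$, depending on $t$, in which $F_t=X_1X_2-\rho_i(t)$. Here $-\rho_i(t)$ is the critical value of $F_t$, so $\rho_i(t)=t_i+O(|t|^2)$. Thus $\rho_1,\dots,\rho_{n-1}$ are local coordinates at $t=0$.

Let $\mathcal O=\mathbf C[[\tau]]$, with fraction field $K$. By an *arc* we mean a nonzero element $t(\tau)$ of $(\tau\mathcal O)^{n-1}$. Put $l_i=\operatorname{ord}_\tau\rho_i(t(\tau))$. Each $l_i$ is a positive integer or $\infty$, and not all are $\infty$. The *weight* of the arc is the vector $w=w(l)$ given by
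$$w_i=\frac{1/l_i}{1/l_1+\cdots+1/l_{n-1}}.$$
It lies in the simplex $\Delta$ of nonnegative vectors with sum 1. We write $\|\cdot\|$ for the sum of the absolute values of the entries of a vector.

**Lemma II.2:** *Let $t(\tau)$ be an arc of weight $w$. Let $f\in K[x,y]$ have degree at most $\delta$ and not be divisible by $F_{t(\tau)}$. Then the order $\alpha$ of $f$ along $L$, on the surface $\Sigma_{t(\tau)}\subset\mathbf P^2_{\mathcal O}$, is finite. The nonzero rational function $\bar f=(\tau^{-\alpha}f)|_L\in\mathbf C(x)$ has a pole of order at most $(n-1)\delta w_i$ at $a_i$, a pole of order at most $\delta$ at $\infty$, and no other poles.*

**Proof:** Regard $f$ as a form of degree $\delta$, and let $\beta$ be its order along $Q$. Up to sign, $F_t$ is monic in $y$. After replacing $f$ by its remainder and multiplying by a power of $\tau$, we may assume that $f$ has coefficients in $\mathcal O$ and is nonzero on $\Sigma_0$. So at least one of $\alpha$ and $\beta$ is finite.

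At a node with $l_i<\infty$, the complete local ring of the surface is $\mathcal O[[X_1,X_2]]/(X_1X_2-\tau^{l_i})$, where $X_1$ is a coordinate on $L$. Writing $f=\sum_{k\in\mathbf Z}c_kX_1^k$, we have
$$\alpha=\min_k\operatorname{ord}_\tau c_k,\qquad \beta=\min_k(\operatorname{ord}_\tau c_k+kl_i).$$
Thus both are finite.

Let $k_i$ and $k_i'$ be the orders at the $i$th node of $(\tau^{-\alpha}f)|_L$ and $(\tau^{-\beta}f)|_Q$. If $l_i<\infty$, then $k_i$ is the least $k$ attaining the first minimum, so $\beta\le\alpha+k_il_i$. This and the symmetric inequality give
$$k_i\ge(\beta-\alpha)/l_i,\qquad k_i'\ge(\alpha-\beta)/l_i .$$
These inequalities also hold when $l_i=\infty$. In that case the surface has two branches at the node, each smooth over $\mathcal O$, so $k_i,k_i'\ge0$.

Away from the nodes the surface is smooth over $\mathcal O$, so both restrictions are regular sections of $\mathcal O_{\mathbf P^2}(\delta)$ there. On $Q$ this gives $\sum k_i'\le(n-1)\delta$, and hence $(\alpha-\beta)\sum 1/l_i\le(n-1)\delta$. Therefore $-k_i\le(\alpha-\beta)/l_i\le(n-1)\delta w_i$. On $L$ it gives the remaining assertions. $\diamondsuit$

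The next lemma says that the weight must vary on any surface of smoothings.

**Lemma II.3:** *Let $S$ be an irreducible germ of an analytic surface at $0\in\mathbf C^{n-1}$, and let $\Omega\subset\Delta$ be the set of weights of arcs in $S$. Then the closure of $\Omega$ contains a connected set $W$ having points $w,w'$ with $\|w-w'\|\ge 2/(n-1)$.*

**Proof:** If $\rho_i$ vanishes identically on $S$, then $w_i=0$ on $\Omega$, and we ignore the index $i$. Choose a resolution $S'\to S$ such that the fiber $E$ over $0$ is a curve and the zeros of the remaining $\rho_i$ form a divisor with simple normal crossings. Since the germ is irreducible, $E$ is connected.

For a component $C$ of this divisor, let $l(C)$ be the vector of orders of the $\rho_i$ along $C$. If $C\subset E$, all entries of $l(C)$ are positive. Otherwise some entry is zero, because $0$ is the only common zero of the $\rho_i$.

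Suppose $C\subset E$ meets another component $C'$. Monomial arcs through the crossing point have order vectors $kl(C)+k'l(C')$, for arbitrary positive integers $k$ and $k'$. Hence the closure of $\Omega$ contains the closure of the path
$$s\mapsto w\bigl(l(C)+s\,l(C')\bigr),\qquad 0\le s<\infty .$$
If $C'\subset E$, this path tends to $w(l(C'))$. The union $W$ of the closures of all these paths is therefore connected.

Take $w=w(l(C))$ for some $C\subset E$, and choose $i$ with $w_i\ge1/(n-1)$. Since $S$ is a surface, $\rho_i$ vanishes on a curve through $0$. The proper transform $C'$ of a branch of this curve meets $E$. Along the corresponding path, the $i$th order tends to infinity while some other order stays constant. So $W$ contains a point $w'$ with $w_i'=0$, and then $\|w-w'\|\ge2w_i$. $\diamondsuit$

Finally, fix $\eta\in\mathbf C[x]$. For a nonzero $g=\sum G_j(x)(u-\eta)^j\in\mathbf C(x)[u]$ and a real number $\sigma\ge0$, put
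$$v_\sigma(g)=\min_j\,(\operatorname{ord}_0G_j+\sigma j).$$
Each $v_\sigma$ is a valuation. The value $v_0(g)$ is also the least order at $0$ of a coefficient of $g$ as a polynomial in $u$.

**Lemma II.4:** *Let $g=\sum_{j\le b}g_ju^j$ and $g'=\sum_{j\le b'}g'_ju^j$ be nonzero elements of $\mathbf C(x)[u]$, with $b,b'\ge1$ and $g_b\ne0$. Let $R\in\mathbf C(x)$ be their resultant, formed with the degrees $b$ and $b'$.*

*(a) $R$ is an integer combination of products of $b'$ coefficients of $g$ and $b$ coefficients of $g'$, whose subscripts sum to $bb'$. Each product involves $g_0$ or $g_0'$, and each involves $g_b$ or $g'_{b'}$.*

*(b) If $v_0(g)=0$ and $v_0(g')\ge0$, then $\operatorname{ord}_0R\ge v_\sigma(g)v_\sigma(g')/\sigma$ for all $\sigma>0$.*

**Proof:** (a) The first statement is the usual homogeneity and isobarity of the resultant. The second holds because the universal resultant vanishes when $g_0=g_0'=0$, and when $g_b=g'_{b'}=0$.

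(b) Translating $u$ does not change $R$, so we may assume $\eta=0$. Factor $g=g_b\prod(u-\zeta_k)$ over the Puiseux series in $x$. Then $R=g_b^{b'}\prod g'(\zeta_k)$. Since $v_0(g)=0$, we have
$$\operatorname{ord}g_b+\sum_{\operatorname{ord}\zeta_k<0}\operatorname{ord}\zeta_k=0,\qquad v_\sigma(g)=\sum_{\operatorname{ord}\zeta_k\ge0}\min(\sigma,\operatorname{ord}\zeta_k).$$
The coefficients of $g'$ have nonnegative order. So $\operatorname{ord}g'(\zeta_k)$ is at least $b'\operatorname{ord}\zeta_k$ if $\operatorname{ord}\zeta_k<0$, and is at least $\min(\sigma,\operatorname{ord}\zeta_k)\,v_\sigma(g')/\sigma$ otherwise. Summing gives the result. $\diamondsuit$

## III. Negative Curves on a Ruled Surface

In this section we study curves on $L\times\mathbf P^1$, given as polynomials $g=\sum g_j(x)u^j$. Let $P$ be the $r$-dimensional space of polynomials in $x$ of degree less than $r$, and fix $\eta\in P$.

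For $w\in\Delta$ and $a\in L$, define
$$\theta_a(w)=\begin{cases}n(n-1)w_i,& a=a_i,\\ n,& a=\infty,\\ 0,&\text{otherwise.}\end{cases}$$
Thus $\sum_a\theta_a(w)=n^2$. For nonzero $g\in\mathbf C(x)[u]$, put
$$\nu_{a,w}(g)=\min_j\bigl(\operatorname{ord}_ag_j-j\theta_a(w)\bigr),\qquad H_w(g)=-\sum_{a\in L}\nu_{a,w}(g),$$
$$v(g)=v_r(g)-v_0(g),\qquad \Phi_w(g)=\frac{v(g)}{\sqrt r}-\frac{H_w(g)}{n}.$$

The functions $H_w$, $v$ and $\Phi_w$ take products to sums and vanish on nonzero elements of $\mathbf C(x)$. If $g$ has degree $b$ in $u$, then
$$H_w(g)\ge n^2b,\qquad |H_w(g)-H_{w'}(g)|\le b\,\|\theta(w)-\theta(w')\|. \tag{1}$$
The first inequality follows by taking $j=b$ in each minimum, and the second is clear from the definition.

We say that $g$ is *negative at $w$* if $\Phi_w(g)>0$. For rational $w$, the number $H_w(g)^2/n^2-v(g)^2/r$ can be read as a self-intersection on a weighted blowing up of a cone over $L$. This explains the term, but we will not need that interpretation.

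**Proposition III.1:** *For each $w\in\Delta$, up to a factor in $\mathbf C(x)$, at most one irreducible $g\in\mathbf C(x)[u]$ is negative at $w$.*

**Proof:** Let $g$ and $g'$ be coprime, of positive degrees $b$ and $b'$, and scaled so that $v_0(g)=v_0(g')=0$. Write $H=H_w(g)$ and $H'=H_w(g')$. The resultant $R$ is nonzero. By Lemma II.4 we have $\operatorname{ord}_0R\ge v(g)v(g')/r$, and for $a\neq0$,
$$\operatorname{ord}_aR\ge b'\nu_{a,w}(g)+b\,\nu_{a,w}(g')+bb'\theta_a(w).$$
The orders of $R$ sum to zero. Hence, by (1),
$$\frac{v(g)v(g')}{r}\le b'H+bH'-n^2bb'=\frac{HH'-(H-n^2b)(H'-n^2b')}{n^2}\le\frac{HH'}{n^2}.$$
So $g$ and $g'$ are not both negative at $w$. $\diamondsuit$

We now bound the set of weights at which a single curve can be negative.

**Proposition III.2:** *Let $0\le c\le n-1$, and suppose the coefficients of $\eta$ generate a field of transcendence degree at least $r-c$ over $\mathbf Q$. If an irreducible $g\in\mathbf C(x)[u]$ is negative at both $w$ and $w'$, then*
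$$\|\theta(w)-\theta(w')\|<2(c+1).$$

**Proof:** Scale $g$ so that its coefficients $g_j$ are polynomials with no common zero. Let $b$ be its degree in $u$, and write $v=v(g)=v_r(g)$, $H=H_w(g)$ and $H'=H_{w'}(g)$. By negativity and (1), we have $v>n^2b$.

Let $\sigma\le r$ be the least number with $v_\sigma(g)=v$. Since $v_0(g)=0$, we have $v\le\sigma b$, and so $\sigma>n^2>c+1$. Write $g=\sum G_j(u-\eta)^j$. By the minimality of $\sigma$, the minimum defining $v_\sigma(g)$ is attained at some $j\ge1$. Hence
$$v_\sigma(\partial g/\partial u)=v-\sigma .$$

Let derivations $\delta$ of the field $\mathbf C$ act on polynomials through their coefficients. By hypothesis, the polynomials $\delta\eta$ form a subspace of $P$ of dimension at least $r-c$. Their orders at $0$ therefore omit at most $c$ of the values $0,\dots,r-1$. The interval $[\sigma-c-1,\sigma)$ contains $c+1$ of these values, so we can choose $\delta$ with $\operatorname{ord}_0\delta\eta$ in this interval. Put
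$$g'=\delta g=\sum_j(\delta G_j)(u-\eta)^j-(\delta\eta)\,\frac{\partial g}{\partial u}.$$
The value of $v_\sigma$ on the sum is at least $v$, while its value on the last term lies in $[v-c-1,v)$. Thus
$$v-c-1\le v_\sigma(g')<v .$$
In particular, $g$ does not divide $g'$ in $\mathbf C[x,u]$, nor, by Gauss's lemma, in $\mathbf C(x)[u]$. So the resultant $R$ of $g$ and $g'$, formed with both degrees equal to $b$, is a nonzero polynomial in $x$. Lemma II.4(b), together with $\sigma\le r$ and $v\le\sigma b$, gives
$$\operatorname{ord}_0R\ge\frac{v(v-c-1)}{\sigma}\ge\frac{v^2}{r}-(c+1)b. \tag{2}$$

Now let $a$ be one of $a_1,\dots,a_{n-1},\infty$. The $a_i$ are algebraic numbers, so $\delta a_i=0$, and $\delta$ does not raise degrees. Hence $\operatorname{ord}_ag_j'\ge\operatorname{ord}_ag_j$. Both orders are therefore at least the larger of
$$A(j)=\nu_{a,w}(g)+j\theta_a(w)\quad\text{and}\quad A'(j)=\nu_{a,w'}(g)+j\theta_a(w').$$
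The larger of these is $\tfrac12(A(j)+A'(j))+\tfrac12|A(j)-A'(j)|$.

By Lemma II.4(a), each term of $R$ has $2b$ factors whose subscripts sum to $b^2$. One of the subscripts is $0$ and another is $b$. Also
$$|A(0)-A'(0)|+|A(b)-A'(b)|\ge b\,|\theta_a(w)-\theta_a(w')|.$$
It follows that
$$\operatorname{ord}_aR\ge b\bigl(\nu_{a,w}(g)+\nu_{a,w'}(g)\bigr)+\frac{b^2}{2}\bigl(\theta_a(w)+\theta_a(w')\bigr)+\frac b2\,|\theta_a(w)-\theta_a(w')|. \tag{3}$$

At all other points of $L$, the function $R$ is regular and $\nu_{a,w}(g)=\nu_{a,w'}(g)=0$. Summing (2) and (3), we get
$$0\ge\frac{v^2}{r}-\bigl(bH+bH'-n^2b^2\bigr)+b\Bigl(\tfrac12\|\theta(w)-\theta(w')\|-c-1\Bigr).$$
Now $2bH-n^2b^2\le H^2/n^2<v^2/r$, and likewise for $H'$. So the first two terms on the right have a positive sum, and the last term must be negative. $\diamondsuit$

**Corollary III.3:** *Let $\eta$ be as in Proposition III.2. Let $W\subset\Delta$ be a connected set having points $w,w'$ with $\|w-w'\|\ge2/(n-1)$. Then there is a point of $W$ at which no nonzero element of $\mathbf C(x)[u]$ is negative.*

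**Proof:** If a polynomial is negative at a point, so is one of its irreducible factors. For irreducible $g$, the set of points of $W$ at which $g$ is negative is open. By Proposition III.1, these sets are disjoint for nonassociated $g$. If they covered $W$, one of them would equal $W$. But
$$\|\theta(w)-\theta(w')\|=n(n-1)\|w-w'\|\ge2n\ge2(c+1),$$
so this would contradict Proposition III.2. $\diamondsuit$

## IV. Codimensions

We first treat points which are infinitely near along a smooth curve. The case of distinct points then reduces to this one.

Let $h\in\mathbf C[x]$ be monic of degree $r$, and let $p\in P$. The algebra $\mathbf C[x,y]/(h,y-p)^m$ has the basis $x^ih^j(y-p)^k$, where $i<r$ and $j+k<m$. The coordinates of a given polynomial in this basis depend polynomially on $h$ and $p$. So the pairs $(h,p)$ for which $(h,y-p)^m$ contains a nonzero polynomial of degree at most $d$ form a closed subset $A_{d,m}$ of $\mathbf C^{2r}$. Put
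$$Y_{d,m}=\{p\in P:(x^r,p)\in A_{d,m}\}.$$

### IV.1. Points infinitely near along a smooth curve

**Theorem IV.1:** *If $d<m\sqrt r$, then every component of $Y_{d,m}$ has codimension at least $n-2$ in $P$. If $r=n^2$, every component has codimension at least $n-1$.*

**Proof:** Let $Y$ be a component, of codimension $c$. Scaling $y$ preserves $Y$, so $0\in Y$. Suppose that $c\le n-3$.

*Step 1: a surface of smoothings.* Let $V$ be the closure in $\mathbf C^{n-1}\times P\times P\times\mathbf C$ of
$$\{(t,p,\eta,s):\ p\in Y,\ s\neq0,\ F_t(x,p(x))\equiv s\,\eta(x)\bmod x^r\}.$$
This set is isomorphic to $\mathbf C^{n-1}\times Y\times\mathbf C^*$, and it contains $(0,0,0,s)$ for all $s\ne0$. So $V$ is irreducible, and $V_0=V\cap\{s=0\}$ contains the origin and has pure dimension $n-1+r-c$.

On $V_0$ we have $F_t(x,p)\equiv0\bmod x^r$. The polynomial $(\partial F_0/\partial y)(x,0)=q(x)$ is a unit modulo $x^r$. By the implicit function theorem, the congruence has a unique solution $p=p_t$ near $(t,p)=(0,0)$, and $p_0=0$.

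Thus $V_0\cap\{t=0\}$ has a component through the origin on which $p=0$, and its dimension is at least $r-c$. This component dominates the space of some $r-c$ of the coefficients of $\eta$. We can therefore fix $\eta$ such that $(0,0,\eta,0)\in V_0$ and $r-c$ of its coefficients are algebraically independent over $\mathbf Q$.

Fixing $\eta$ imposes $r$ equations on $V_0$. What remains has dimension at least $n-1-c\ge2$ at $(0,0,\eta,0)$, and near this point it embeds in the space of the parameters $t$. So there is an irreducible surface germ $S$ at $0\in\mathbf C^{n-1}$ such that
$$(t,p_t,\eta,0)\in V_0\quad\text{for all }t\in S.$$

*Step 2: sections on the normal cone.* Let $M$ be the space of polynomials $\sum_{j\le d/n}f_j(x,y)u^j$ with $\deg_yf_j<n$ and $\deg f_j\le d-nj$. For $s\ne0$, the substitution $u=F_t/s$ identifies $M$ with the polynomials in $x,y$ of degree at most $d$, by repeated division by $F_t$.

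Let $V'$ be the open subset of $V$ where $(\partial F_t/\partial y)(0,p(0))\ne0$. For a point $(t,p,\eta',s)$ of $V'$, consider the surface $F_t(x,y)=su$ in $\mathbf C^3$ at the point $(0,p(0),\eta'(0))$. There $x$ and $u-\eta'(x)$ are local coordinates, and $y$ is a power series in them whose coefficients are regular functions on $V'$. Expanding gives a linear map
$$M\to\mathbf C[[x,u-\eta']]/(x^r,u-\eta')^m, \tag{4}$$
whose matrix is regular on $V'$.

Since $F_t(x,p)\equiv s\eta'\bmod x^r$, uniqueness of the series $y$ shows that $y-p\in(x^r,u-\eta')$. If $s\neq0$, we also have $u-\eta'\in(x^r,y-p)$, so the two ideals are equal. Then (4) is not injective, because $p\in Y$. Its maximal minors thus vanish on a dense subset of $V'$, and hence on all of $V'$.

*Step 3: restriction to the line.* Let $t(\tau)$ be an arc in $S$, of weight $w$. By Step 2, at the point $(t(\tau),p_{t(\tau)},\eta,0)$ the map (4) has a nonzero element $\sum f_ju^j\in M\otimes K$ in its kernel. A nonzero $f_j$ is not divisible by $F_{t(\tau)}$, since its degree in $y$ is less than $n$. So Lemma II.2 applies to it. Multiply by a power of $\tau$ so that the least order of the $f_j$ along $L$ is zero, and put
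$$g=\sum_jg_ju^j\in\mathbf C(x)[u],\qquad g_j=f_j|_L .$$
Then $g\neq0$.

Since $s=0$, the series $y$ lies in $\mathcal O[[x]]$, and it reduces to $0$ modulo $\tau$. The expansions of the $f_j$ lie in $\mathcal O[[x]]$ and reduce to the Taylor series of the $g_j$. The vanishing of (4) says that the coefficient of $x^i(u-\eta)^j$ is zero whenever $i+rj<rm$. This persists modulo $\tau$, so $v_r(g)\ge rm$.

By Lemma II.2, we have $\operatorname{ord}_ag_j\ge-(d-nj)\theta_a(w)/n$ for every $a\in L$. Hence $\nu_{a,w}(g)\ge-d\,\theta_a(w)/n$. Put $k=v_0(g)=\nu_{0,w}(g)\ge0$. Then $H_w(g)\le nd-k$ and $v(g)\ge rm-k$. Since $n\le\sqrt r$, we obtain
$$\Phi_w(g)\ge m\sqrt r-d+k\Bigl(\frac1n-\frac1{\sqrt r}\Bigr)\ge m\sqrt r-d>0. \tag{5}$$

*Step 4: the contradiction.* The bound in (5) does not depend on the arc, and $g$ has degree at most $d/n$ in $u$. By (1), some polynomial is therefore negative at each point of the closure of the set of weights of arcs in $S$. By Lemma II.3 and our choice of $\eta$, this contradicts Corollary III.3. So $c\ge n-2$.

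*The case of a square.* Now let $r=n^2$, and suppose $c\le n-2$. We first check that $F_t$ is irreducible for small $t\neq0$. Otherwise, along a sequence of nonzero $t$ tending to $0$, it would have a linear factor $y-\alpha-\beta x$ with $\alpha,\beta\to0$. Then
$$(\alpha+\beta x)q(x)-(\alpha+\beta x)^n=T_t(x).$$
The coefficient of $x^n$ gives $\beta=0$. The coefficient of $x^{n-1}$ then gives $\alpha=0$, so $t=0$, a contradiction.

The pairs $(t,p)\in\mathbf C^{n-1}\times Y$ with $F_t(x,p)\equiv0\bmod x^r$ form a set of dimension at least $n-1-c\ge1$ at the origin. So $p=p_t$ lies in $Y$ for some small $t\ne0$. Let $f\in(x^r,y-p)^m$ be nonzero of degree at most $d$, and write $f=F_t^jf'$ with $F_t\nmid f'$.

Give $x$ and $y-p$ the weights $1$ and $r$. Then $F_t$ has weighted order exactly $r$, so $f'$ has weighted order at least $r(m-j)$. On $\Sigma_t$ the function $y-p$ vanishes to order at least $r$ at $(0,p(0))$, so $f'$ meets $\Sigma_t$ there at least $r(m-j)$ times. Bézout's theorem gives $r(m-j)\le n(d-nj)$. Thus $d\ge nm$, contrary to hypothesis. $\diamondsuit$

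### IV.2. Distinct points

**Proof of Theorem I.1:** Let $B$ be a component of $B_{d,m}$ of codimension $c$, where $d<m\sqrt r$. Choose coordinates so that a general member of $B$ lies in the affine plane and has distinct $x$-coordinates. Its ideal is then $(h,y-p)$ for a unique pair $(h,p)$, and this pair determines the tuple up to order. So $A_{d,m}$ has a component $A$ of dimension at least $2r-c$.

The maps $(x,y)\mapsto(\lambda x,\lambda^ry)$ preserve $A$. They scale the coefficients of $h-x^r$ and of $p$ by positive powers of $\lambda$. Letting $\lambda\to0$ shows that $(x^r,0)\in A$. Hence $A\cap\{h=x^r\}$ is nonempty, and so has dimension at least $r-c$. Thus $Y_{d,m}$ has a component of codimension at most $c$. Theorem IV.1 now gives $c\ge n-2$, and $c\ge n-1$ if $r$ is a square.

For the upper bounds, note that an irreducible subvariety of $U_r$ consisting of exceptions lies in a single $B_{d,m}$, since $\mathbf C$ is uncountable. Requiring $n+1$ of the points to be collinear defines such a subvariety, because $n+1>\sqrt r$. Its codimension is $n-1$.

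If $r=10$ or $11$, then $10>3\sqrt r$. So the tuples whose first ten points lie on a cubic are exceptions. They form a hypersurface, and hence $c(r)=1=n-2$. $\diamondsuit$

**Proof of Corollary I.2:** By Theorem I.1, each $B_{d,m}$ with $d<m\sqrt r$ has dimension at most $2r-n+2$. It therefore contains no subvariety of codimension at most $n-3$, which gives (a). It is defined over $\mathbf Q$, which gives (b). If $2k\le n-3$, its dimension is less than $2(r-k)$, so its projection to $U_{r-k}$ is not dense. This gives (c).

Now suppose the points satisfy Nagata's inequality. By Lemma II.1, the ideal $I_{mZ}$ is zero in degrees less than $m\sqrt r$. Let $\mathcal F_d=de_0-m(e_1+\cdots+e_r)$. If $d>(m+1)\sqrt r-3$, then
$$\mathcal F_d-K_X=(d+3)e_0-(m+1)(e_1+\cdots+e_r)$$
is numerically effective and big, again by Lemma II.1. The Kawamata–Viehweg theorem [7, Theorem 4.3.1] gives $h^1(X,\mathcal F_d)=0$. That is, $mZ$ imposes independent conditions in degree $d$.

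The least such integer $d$ is at most $(m+1)\sqrt r-2$, and $I_{mZ}$ is $(d+1)$-regular. Hence $I_{mZ}$ has no minimal generator in a degree greater than $(m+1)\sqrt r-1$. $\diamondsuit$

**Example IV.2:** For $r\ge16$, Nagata's inequality holds at a very general point of every irreducible hypersurface of $U_r$. This includes any hypersurface along which the Hilbert function or the resolution of some $I_{mZ}$ differs from the generic one. Thus, from sixteen points on, no single condition on the points changes the asymptotic initial degree, as lying on a cubic does for ten points.

**Example IV.3:** Let $r=101$, so that $n=10$. Given 98 very general points, every choice of three further points yields a configuration satisfying Nagata's inequality. For such a configuration and every $m$, the minimal generators of $I_{mZ}$ lie in at most ten consecutive degrees, beginning with $\lceil m\sqrt{101}\,\rceil$. The exceptions in $U_{101}$ have codimension 8 or 9, and eleven collinear points give a family of exceptions of codimension 9.
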